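\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Non-fixation at Criticality for Activated Random Walk on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Activated Random Walk on $\Z$ with symmetric jumps and sleep rate $\lambda\in(0,\infty)$. For every stationary ergodic initial state of active particles, we show that the system stays active if and only if its density is at least the critical density $\mu_c(\lambda)$. In particular there is no fixation at criticality. We also prove that $\mu_c(\lambda)/\sqrt\lambda$ converges as $\lambda\to0$, and that $1-\mu_c(\lambda)$ is within constant factors of $e^{-2\lambda}$ for all $\lambda$.
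\end{abstract}
\maketitle

\section{The model description and main results}

\textbf{Activated Random Walk} (ARW) is a conservative particle system that serves as a test case for the theory of self organized criticality \cite{DRS,Rolla}. Its particles are either active or asleep. An active particle jumps to a uniformly chosen neighbour at rate $1$ and, when alone at its site, falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle stays in place until another particle arrives and wakes it. We work on $\Z$, and start from a stationary ergodic configuration of active particles with finite density $\mu$. Any such system is denoted by ${\rm ARW}(\mu,\lambda)$.

There is a critical density $\mu_c(\lambda)$, the same for all initial laws, below which the system fixates and above which it stays active \cite{RS,RSZ}. Basu, Ganguly and Hoffman \cite{BGH} proved that for each $\mu>0$ the system stays active once $\lambda$ is small enough. To obtain the optimal form of their theorem one has to answer two questions.

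\medskip
\textbf{Question 1.} Does the system stay active when $\mu=\mu_c(\lambda)$?

\medskip
\textbf{Question 2.} How does $\mu_c(\lambda)$ behave as $\lambda\to0$ and as $\lambda\to\infty$?

\medskip
Our main result settles the first question for every sleep rate and every initial law.

\begin{theorem}\label{main}
Let $\lambda\in(0,\infty)$. For every stationary ergodic initial configuration of active particles, ${\rm ARW}(\mu,\lambda)$ on $\Z$ almost surely stays active if $\mu\ge\mu_c(\lambda)$, and almost surely fixates otherwise.
\end{theorem}

The next two results concern the second question.

\begin{theorem}\label{small}
The limit $\kappa=\lim_{\lambda\to0}\mu_c(\lambda)/\sqrt\lambda$ exists. It is given by formula \eqref{kappa} in terms of a Brownian version of the model, and $2\sqrt2/\pi\le\kappa\le e/\sqrt2$.
\end{theorem}

\begin{theorem}\label{large}
There are absolute constants $c,C>0$ such that for all $\lambda>0$,
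\[
c\,e^{-2\lambda}\le 1-\mu_c(\lambda)\le C\,e^{-2\lambda}.
\]
\end{theorem}

In the form used in \cite{BGH}, these results read as follows.

\begin{corollary}\label{cor}
For each $\mu\in(0,1)$ there is $\lambda_\mu\in(0,\infty)$ such that ${\rm ARW}(\mu,\lambda)$ stays active if and only if $\lambda\le\lambda_\mu$. Moreover $\lambda_\mu\sim\mu^2/\kappa^2$ as $\mu\to0$, and $\lambda_\mu=\frac12\log\frac1{1-\mu}+O(1)$ as $\mu\to1$.
\end{corollary}

\begin{rem}
Theorem \ref{main} covers initial states in which the number of particles in every interval is within a constant of its mean. So activity at $\mu_c$ cannot be explained by an excess of particles in some region. For $\lambda=\infty$ the theorem is false: the critical density is $1$, and the state with one particle per site fixates.
\end{rem}

\subsection{Background}
Rolla and Sidoravicius \cite{RS} showed that $\frac\lambda{1+\lambda}\le\mu_c\le1$. After \cite{BGH} had established that $\mu_c\to0$ as $\lambda\to0$, Asselah, Rolla and Schapira \cite{ARS} proved that $\mu_c$ is of order $\sqrt\lambda$ in this limit. For large $\lambda$, Hoffman, Richey and Rolla \cite{HRR} obtained $1-\mu_c\ge e^{-C\lambda}$. In the other direction, Kaufman and Meisel \cite{KM} showed that $1-\mu_c$ decays faster than every power of $\lambda$, and left open whether the decay is exponential. Theorem \ref{large} closes this gap and identifies the exponent.

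Hoffman, Johnson and Junge \cite{HJJ} proved the density conjecture on the line. They encoded odometers as paths in a process that they call layer percolation, and identified $\mu_c$ with a superadditive growth rate of that process. Forien \cite{Forien} later proved superadditivity directly for ARW. Subsequent work treats the subcritical odometer \cite{JR}, supercritical states with sleeping particles \cite{FHJ}, and the stationary state on an interval \cite{JJM}. To our knowledge, non-fixation at the critical density itself was known only for totally asymmetric jumps and for $\lambda=\infty$, with independent initial data in both cases; see \cite{CRS}.

We rely on several ideas from this literature. The paths of \S\ref{s:paths}, their invariance and superadditivity, and the identity \eqref{ident} are due to \cite{HJJ}. We give proofs because we need these facts at stopping times and in our own coordinates. The comparison of a box with a point in \S\ref{s:small} follows the general plan of the upper tail bound in \cite{HJJ}. Union bounds over odometers go back to \cite{BGH}. The toppling order in \S\ref{s:large} is close to the carpet procedure of \cite{HRR}.

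\section{Formal definitions and setup}
All intervals are intervals of integers. A \emph{configuration} $\eta$ assigns a number $\eta(x)\ge0$ of active particles to each site, and $\eta(I)=\sum_{x\in I}\eta(x)$. Put $p=\lambda/(1+\lambda)$.

\begin{definition}
The system \textbf{fixates} if the state of each site changes only finitely often. If not, it \textbf{stays active}.
\end{definition}

Each site carries an infinite stack of instructions. The instructions are independent of each other and of $\eta$. Each one is \emph{sleep} with probability $p$, and \emph{left} or \emph{right} with probability $(1-p)/2$ each. To \emph{topple} a site is to apply its first unused instruction to a particle there. This is \emph{legal} if the site holds an active particle. A sleep instruction has no effect at a site with two or more particles.

To \emph{stabilize} a finite interval $V$, we make legal topplings in $V$ until it has no active particle, discarding the particles that exit. The number $u_V(x)$ of topplings at $x$ is the \emph{odometer}. We use the following known facts.

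\begin{lemma}[\cite{RS,RSZ}]\label{known}
The odometer $u_V$ does not depend on the order of topplings, and it increases to a limit $u$ as $V\uparrow\Z$. If $\eta$ is stationary and ergodic with finite density $\mu$, then
\[
\P(\text{the system fixates})=\P(u(0)<\infty)\in\{0,1\}.
\]
There is a number $\mu_c(\lambda)$, not depending on the law of $\eta$, such that this probability is $1$ if $\mu<\mu_c(\lambda)$ and $0$ if $\mu>\mu_c(\lambda)$.
\end{lemma}

\subsection{Key ideas and outline of the proofs}
Close one end of an interval of length $n$ and inject particles there. Let $H_n$ be the largest number that can be injected before one exits at the other end. This process is superadditive at stopping times. So if $\rho$ is its growth rate, the centred process $X_n=H_n-\rho n$ has nonpositive mean at every bounded stopping time.

Suppose that a long interval with about $\rho n$ particles is very likely to keep almost all of them. If its final state has a deficit in some left part, then it has a matching surplus in the remaining right part. By reflection symmetry, the lower tail of $\min X$ is then bounded by the upper tail of $\max X$. We stop $X$ when it reaches the median of its maximum. This makes a gain with probability $1/2$, while large losses are rare and have geometric tails. The stopped process therefore has positive mean, a contradiction. Since fixation at density $\rho$ would produce such intervals, Theorem \ref{main} follows.

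For Theorem \ref{small}, a fixed number of particles has a Brownian scaling limit, and superadditivity gives the lower bound. The main work is a finite size upper bound on $\rho$ that survives the limit $\lambda\to0$. For Theorem \ref{large} we always topple the leftmost active particle. In a fully occupied stretch of length $g$ it wakes others at rate about $\frac12\log g$. This balances the sleep rate when $g$ is of order $e^{2\lambda}$.

\subsection{Organization of the paper}
In \S\ref{s:finite} we reduce Theorem \ref{main} to Lemmas \ref{sub} and \ref{key}. The first is proved in \S\ref{s:paths}, where $H_n$ is introduced, and the second in \S\ref{s:key}. Three estimates on paths are collected in \S\ref{s:prelim}. Theorems \ref{small} and \ref{large} are proved in \S\ref{s:small} and \S\ref{s:large}, and \S\ref{s:open} lists what remains open.

\section{Finite volume dynamics and least action}\label{s:finite}
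We allow an end of an interval to be \emph{reflecting}. A particle that jumps out at such an end comes straight back, and this counts as one departure and one arrival.

Let $V$ be an interval, possibly infinite. For $v:V\to\{0,1,\dots\}$, consider the first $v(y)$ instructions at each $y\in V$. Let ${\rm in}_v(x)$ and ${\rm out}_v(x)$ be the numbers of arrivals at $x$ and departures from $x$ that they prescribe. We call $v$ a \textbf{supersolution} for $\eta$ if, for all $x\in V$,
\begin{equation}\label{super}
\eta(x)+{\rm in}_v(x)-{\rm out}_v(x)\le\mathbf 1\{v(x)\ge1\text{ and instruction number $v(x)$ at $x$ is sleep}\}.
\end{equation}
The odometer of any legal stabilizing sequence is a supersolution, and the left side is then the final number of particles at $x$. The next lemma is a form of the least action principle in \cite{HJJ}. It shows in particular that the order of topplings is also irrelevant with reflecting ends.

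\begin{lemma}\label{lap}
If $v$ is a supersolution, no legal sequence in $V$ topples a site $x$ more than $v(x)$ times.
\end{lemma}
\begin{proof}
Consider the first toppling that would break this rule, say at $x$. At that moment $x$ holds an active particle, and the number of particles at $x$ is at most the left side of \eqref{super}. So there is exactly one particle, and the last instruction used at $x$ was sleep. The site was occupied when that instruction was used, and nothing has left since. Hence the particle was alone and fell asleep, and nothing has arrived to wake it. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
In \eqref{rho} we define a constant $\rho=\rho(\lambda)\in(0,1]$ with the following two properties.

\begin{lemma}\label{sub}
We have $\rho\le\mu_c$.
\end{lemma}

\begin{lemma}\label{key}
For every $\lambda$ and every integer $K\ge1$ there is $n_0$ with the following property. Let $n\ge n_0$, and let $\eta$ be a deterministic configuration with $\eta([1,n])\ge\rho n-K$. Let $M$ be the number of particles that exit when $[1,n]$ is stabilized, with neither end reflecting. Then
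\[
\P(M>K)>1/100.
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\eta$ is stationary and ergodic with density $\mu$, and that the system fixates. We show that $\mu<\rho$.

Choose $K$ with $\P(u(0)+u(1)>K/2)<1/200$. Call a site $x$ \emph{good} if
\[
\P\big(u(x)+u(x+1)>K/2\,\big|\,\eta\big)\le1/200 .
\]
The good sites are determined by $\eta$ and have a positive density $q$. If $x<y$ are good, the number of exits when $[x+1,y]$ is stabilized is at most $u(x+1)+u(y)$. Given $\eta$, this exceeds $K$ with probability at most $1/100$. So if $y-x\ge n_0$, Lemma \ref{key} forces
\[
\eta([x+1,y])<\rho(y-x)-K .
\]
Sum this over the intervals between every $n_0$-th good site. The ergodic theorem gives $\mu\le\rho-Kq/n_0<\rho$.

By Lemmas \ref{known} and \ref{sub}, the system therefore stays active almost surely when $\mu\ge\mu_c$. It fixates when $\mu<\mu_c$ by Lemma \ref{known}.
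\end{proof}

Since every density below $\mu_c$ fixates, the same proof gives
\begin{equation}\label{ident}
\mu_c=\rho .
\end{equation}

\section{Odometers as paths}\label{s:paths}
\subsection{Cells and paths}
We cut the stack at $x$ into blocks at its left instructions. For $j\ge0$, block $j$ lies between the $j$-th and the $(j+1)$-th left instruction. Let $G_x(j)$ be the number of right instructions in it. These divide the block into slots $k=0,\dots,G_x(j)$. Set $\omega_x(j,k)=1$ if slot $k$ contains a sleep instruction, and $\omega_x(j,k)=0$ otherwise.

The blocks $(G_x(j),\omega_x(j,\cdot))$ are i.i.d. The variable $G_x(j)$ is geometric with mean $1$ and variance $2$. Given all the $G$'s, the marks $\omega$ are independent Bernoulli$(p)$ variables. We add independent blocks with indices $j<0$, and define the nondecreasing function $A_x$ by
\[
A_x(0)=0,\qquad A_x(j+1)-A_x(j)=G_x(j).
\]
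Let $\F_x$ be generated by the blocks at the sites $1,\dots,x$.

A \emph{cell} is a pair $(a,s)\in\Z^2$, with \emph{column} $a$ and \emph{row} $s$. It stands for an edge crossed $a$ times to the right and $a+s$ times to the left. An \textbf{$\eta$-step at $x$} is a move
\begin{equation}\label{step}
(a,s)\ \longrightarrow\ \big(A_x(a+s)+k,\ s+h-\eta(x)\big),
\qquad 0\le k\le G_x(a+s),\quad 0\le h\le\omega_x(a+s,k),
\end{equation}
with integers $k$ and $h$. We call $h$ the \emph{gain}. An \textbf{$\eta$-path} is a sequence of cells $(a_x,s_x)$ in which the cell at time $x$ comes from the previous one by an $\eta$-step at $x$. We write $h_x$ for the gain of that step and $h(I)=\sum_{x\in I}h_x$. A \emph{path} means a $0$-path.

\begin{lemma}\label{dict}
(a) Stabilize $\eta$ on $[1,n]$. For $0\le x\le n$, let $a_x$ and $a_x+s_x$ be the numbers of jumps from $x$ to $x+1$ and from $x+1$ to $x$. Then $(a_x,s_x)$ is an $\eta$-path, and $h_x$ is the number of particles left at $x$.

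(b) Consider an $\eta$-step at $x$ from $(a,s)$ to $(a',s')$, with $a+s\ge0$. There is $v(x)$ such that the first $v(x)$ instructions at $x$ contain $a+s$ left and $a'$ right instructions, and such that \eqref{super} holds at $x$ whenever at most $a$ particles arrive from the left and at most $a'+s'$ from the right.
\end{lemma}
\begin{proof}
In (a), site $x$ used $a_{x-1}+s_{x-1}$ left and $a_x$ right instructions, and this specifies a block and a slot. Conservation of mass shows that $\eta(x)+s_x-s_{x-1}$ particles are left at $x$. If there is one, the last instruction used was a sleep instruction in that slot.

In (b), stop in slot $k$ of block $a+s$, on a sleep instruction if $h=1$. The left side of \eqref{super} is at most $\eta(x)+s'-s=h$.
\end{proof}

\begin{lemma}[Invariance]\label{inv}
Let $\eta$ be deterministic, $\tau$ a finite $(\F_x)$-stopping time, and $c$ an $\F_\tau$-measurable cell. Let $(\bar c_x)_{x\ge\tau}$ be the $\eta$-path from $\bar c_\tau=c$ with $k=h=0$ at every step. There is a copy of the array of blocks, independent of $\F_\tau$, such that $(c_x)_{x\ge\tau}$ is an $\eta$-path if and only if $(c_{\tau+x}-\bar c_{\tau+x})_{x\ge0}$ is a path in the copy. The gains of the two are the same.
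\end{lemma}
\begin{proof}
Write $\bar c_x=(\bar a_x,\bar s_x)$ and $J_x=\bar a_{x-1}+\bar s_{x-1}$. Take block $J_x+j$ at site $x$ as block $j$ at site $x-\tau$ of the copy. The shift $J_x$ depends only on earlier sites, so the copy is i.i.d.\ and independent of $\F_\tau$. Its function $A$ is $j\mapsto A_x(J_x+j)-\bar a_x$. The claim now follows from \eqref{step}.
\end{proof}

\subsection{The growth rate}
For a finite set $B$ of cells, let $H_n(B)$ be the highest row reached at time $n$ by a path that starts in $B$ at time $0$. Put $H_n=H_n(\{(0,0)\})$. Then $H_{n+1}-H_n\in\{0,1\}$. Applying Lemma \ref{inv} to a highest cell at a finite stopping time $\tau$ gives
\begin{equation}\label{restart}
H_{\tau+m}\ge H_\tau+H'_m\qquad\text{for all }m\ge0,
\end{equation}
where $H'$ is a copy of $H$ independent of $\F_\tau$. So $\E H_n$ is superadditive, and we set
\begin{equation}\label{rho}
\rho=\lim_{n\to\infty}\frac{\E H_n}n=\sup_{n\ge1}\frac{\E H_n}n .
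\end{equation}

\begin{lemma}\label{stop}
For every bounded stopping time $\tau$, we have $\E H_\tau\le\rho\,\E\tau$.
\end{lemma}
\begin{proof}
We may assume $1\le\tau\le N$. Put $d(n)=\rho n-\E H_n\ge0$ and $\delta=\E H_\tau-\rho\E\tau$. For $n\ge N$, \eqref{restart} gives $d(n)\le\max_{1\le i\le N}d(n-i)-\delta$. If $\delta>0$, this forces $d(n)\to-\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sub}]
Let $\mu<\rho$ and let $\eta$ be i.i.d.\ Bernoulli$(\mu)$. Choose $m$ with $\E H_m>\mu m$. Given $\eta$, apply Lemma \ref{inv} with $\tau=0$ and $c=(0,0)$. The resulting copy is independent of $\eta$. In it, concatenate optimal paths of length $m$ as in \eqref{restart}. This gives an infinite $\eta$-path from $(0,0)$ whose gains are independent of $\eta$ and satisfy $h([1,x])/x\to\E H_m/m$.

Its rows $s_x=h([1,x])-\eta([1,x])$ tend to infinity. So for some $y$, with positive probability $h([1,x])\ge\eta([y+1,x])$ for all $x>y$. This event is independent of the event that $\eta$ vanishes on $[1,y]$. Hence with positive probability all rows are nonnegative, and by induction so are all columns.

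Lemma \ref{dict}(b) then gives a supersolution on $[1,\infty)$ with no jump from $1$ to $0$. The mirror image of this event on $(-\infty,0]$ is independent of it. On both events we have a supersolution on $\Z$, so $u(0)<\infty$ by Lemma \ref{lap}. Lemma \ref{known} gives $\mu\le\mu_c$.
\end{proof}

In particular $\rho<1$, since $\mu_c<1$ by \cite{HRR}. The strict inequality is also proved directly in \S\ref{s:lower}.

We now check the description of $H_n$ given in the outline, and allow one extra move. A \emph{shortcut} replaces a cell $(a,s)$, between two steps, by a cell $(\tilde a,\tilde s)$ with $\tilde a\ge a$ and $\tilde a+\tilde s\le a+s$.

\begin{lemma}\label{cap}
For $n,k\ge1$, the following are almost surely equivalent.
\begin{enumerate}
\item[(i)] $H_n\ge k$.
\item[(ii)] Some sequence of $0$-steps at $1,\dots,n$ and shortcuts leads from $(0,0)$ to a row at least $k$, through cells with nonnegative coordinates.
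\item[(iii)] If $k$ particles are placed at $n$ and $[1,n]$ is stabilized with its right end reflecting, then no particle exits.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (i) implies (ii). Assume (ii), and define $v$ by Lemma \ref{dict}(b). Across a shortcut, each of the two sites receives no more particles than that lemma allows. Count the $k$ initial particles as arrivals at $n$ from the right. Together with the reflected jumps, they are also within the allowance. So $v$ is a supersolution with no exit, and Lemma \ref{lap} gives (iii). If (iii) holds, the same way of counting turns the jump counts into a path from $(0,0)$ to row $k$, as in Lemma \ref{dict}(a).
\end{proof}

\section{Proof of Lemma \ref{key}}\label{s:key}
We first compare the final configuration with $H$. Stabilize $\eta$ on $[1,n]$, let $M$ be the number of exits, and let $h_x$ be the number of particles left at $x$.

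\begin{lemma}\label{compare}
Given $K\ge1$ and $\e>0$, there is $K'\ge0$ such that for all $n$, all $\eta$ and all increasing Borel sets $U\subset\mathbb R^{n+1}$,
\[
\P\big(M\le K,\ (h([1,x]))_{0\le x\le n}\in U\big)\le\P\big((H_x+K')_{0\le x\le n}\in U\big)+\e .
\]
\end{lemma}
\begin{proof}
Let $B=\{(0,j):0\le j\le K\}$. If $M\le K$, the $\eta$-path of Lemma \ref{dict}(a) starts in $B$. By Lemma \ref{inv} with $c=(0,0)$, we then have $h([1,x])\le H_x(B)$ for all $x\le n$, with the right side computed in a copy of the array.

It remains to compare $H(B)$ with $H$. Let $\theta$ be the first positive multiple of $K$ such that $G_x(j)=0$ and $\omega_x(j,0)=1$ for all $\theta-K<x\le\theta$ and $0\le j\le K$. This is a finite stopping time. A path can stay at $(0,0)$ until time $\theta-K$ and then reach any cell of $B$ at time $\theta$. Hence
\[
H_x\ge H_{\theta+x}-\theta\ge H'_x(B)-\theta\qquad\text{for all }x,
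\]
where $H'(B)$ is a copy of $H(B)$. Choose $K'$ with $\P(\theta>K')\le\e$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Set $\e=1/100$, take $K'$ from Lemma \ref{compare}, and put
\[
L=2K+2K'+1,\qquad X_x=H_x-\rho x .
\]
Call $n$ \emph{bad} if some $\eta$ satisfies $\eta([1,n])\ge\rho n-K$ and $\P(M>K)\le\e$. We must show that only finitely many $n$ are bad. In Steps 1--3 we fix a bad $n$ and such an $\eta$, and take maxima and minima over $0\le x\le n$.

\smallskip
\textbf{Step 1: Reflection.} Let
\[
Y_x=h([1,x])-\rho x,\qquad Y'_x=h([n-x+1,n])-\rho x .
\]
On $\{M\le K\}$ we have $Y_x+Y'_{n-x}=Y_n\ge-2K$ for every $x$. Lemma \ref{compare} therefore gives
\begin{equation}\label{end}
\P(X_n<-L)\le2\e .
\end{equation}
For $t\ge0$ we apply Lemma \ref{compare} twice, the second time to the mirror image of $\eta$:
\begin{align}
\P(\min X<-t-L+1)&\le\P(M\le K,\ \min Y<-t-K'-2K)+2\e\notag\\
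&\le\P(M\le K,\ \max Y'>t+K')+2\e\notag\\
&\le\P(\max X>t)+3\e .\label{reflect}
\end{align}

\textbf{Step 2: Losses have geometric tails.} Let $t\ge0$ be a median of $\max X$. By \eqref{reflect},
\[
\P(\min X<-t-L+1)\le2/3 .
\]
At the first time that $X$ is below $-t-L+1$, it is still at least $-t-L$. Restarting there by \eqref{restart}, we get by induction
\[
\P\big(\min X<-j(t+L)\big)\le(2/3)^j,\qquad j\ge0 .
\]
Together with \eqref{end}, this bounds the negative part of $X_n$:
\[
\E X_n^-\le L+(t+L)\sum_{j\ge0}\min\{2\e,(2/3)^j\}\le L+\frac{t+L}3 .
\]

\textbf{Step 3: Stopping at the median.} Let $\tau$ be the first $x\le n$ with $X_x\ge t$, and let $\tau=n$ if there is none. By Lemma \ref{stop},
\[
0\ge\E X_\tau\ge\frac t2-L-\frac{t+L}3 .
\]
Hence $t\le8L$. So for every bad $n$,
\begin{equation}\label{median}
\P\Big(\max_{x\le n}X_x>8L\Big)\le\frac12 .
\end{equation}

\textbf{Step 4: Conclusion.} Suppose that infinitely many $n$ are bad, and let $S=\{\sup_{x\ge0}X_x>8L\}$. By \eqref{median}, $\P(S)\le1/2$. By \eqref{end}, with probability at least $1-2\e$ we have $X_n\ge-L$ for infinitely many $n$.

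Since $\rho<1$, we can fix $m$ with $(1-\rho)m>9L$. We have $\P(H_m=m)\ge p^m$. So \eqref{restart} gives $\P(S\mid\F_n)\ge p^m$ on $\{X_n\ge-L\}$. By L\'evy's zero-one law, $\P(S\mid\F_n)\to\mathbf 1_S$ almost surely. Hence $\P(S)\ge1-2\e$, a contradiction.
\end{proof}

\section{Technical preliminaries}\label{s:prelim}
The horizontal distance between two paths is a branching process with immigration. Let $Z_0=w\ge0$, and let $Z_x$ be a sum of $Z_{x-1}+k_x$ fresh copies of $G$. Here $0\le k_x\le k$ are deterministic and $k\ge1$. Then $\E Z_n=w+k_1+\dots+k_n$ and $\operatorname{Var}Z_n\le2n(w+kn)$, so
\begin{equation}\label{width}
\E Z_n\le w+kn,\qquad \E Z_n^2\le3(w+kn)^2 .
\end{equation}
In the next two lemmas, $B=[0,w]\times[0,t]$ is a box of cells.

\begin{lemma}\label{first}
Let $\theta=e\sqrt{2\lambda}$. For all $k>0$,
\[
\P(H_n(B)\ge t+k)\le(t+1)(1+w\theta)\,e^{\theta n-2k}.
\]
In particular $\rho\le e\sqrt{\lambda/2}$.
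\end{lemma}
\begin{proof}
By Lemma \ref{inv} and a union bound over rows, we may assume that $t=0$ and that $k$ is an integer. Paths with no gain up to time $x$ end in columns $[0,Z_x]$, where $Z_0=w$ and $Z_x=A_x(Z_{x-1}+1)$. A block has two slots on average. So the expected number of cells reached by a first gain at time $x$ is at most $2p(w+x)$. Restarting from each such cell, we bound the probability by
\[
(2p)^k\sum_{\substack{x_1,\dots,x_k\ge1\\x_1+\dots+x_k\le n}}(w+x_1)\,x_2\cdots x_k
\le e^{\theta n}(1+w\theta)\Big(\frac{2\lambda}{\theta^2}\Big)^k .
\]
Here we used $\sum_{x\ge1}e^{-\theta x}\le\theta^{-1}$ and $\sum_{x\ge1}xe^{-\theta x}\le\theta^{-2}$.
\end{proof}

\begin{lemma}\label{cover}
Suppose that the cells reached from $B$ at time $n$ are covered by an $\F_n$-measurable finite family of translates $(a^i,s^i)+B$. Then for every $\beta>0$,
\[
\beta\rho n\le\log\E\sum_ie^{\beta s^i}.
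\]
\end{lemma}
\begin{proof}
Let $F_j=\E e^{\beta H_{jn}(B)}$. Applying Lemma \ref{inv} to each translate gives $F_{j+1}\le F_j\,\E\sum_ie^{\beta s^i}$. By Jensen's inequality, $\log F_j\ge\beta\E H_{jn}$. Divide by $j$ and let $j\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{small}}\label{s:small}
Throughout this section $\lambda\le1$ and $\ell=\lambda^{-1/2}$.

\subsection{The Brownian model}
Start $k$ labelled active particles at the origin of $[0,\infty)$. Repeat the following \emph{run} as long as some particle is active. The active particle with the smallest label follows a reflected standard Brownian motion for an independent exponential time of mean $1$. It wakes every sleeping particle that it meets, and then falls asleep. Let $\cL_k$ be the supremum of the points visited in all the runs, and set
\begin{equation}\label{kappa}
\kappa=\sup_{k\ge1}\frac k{\E\cL_k}.
\end{equation}
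Since $\P(\cL_1>x)=1/\cosh(\sqrt2x)$, we have $\E\cL_1=\pi/(2\sqrt2)$ and $\kappa\ge2\sqrt2/\pi$.

Let $\tau_k=\min\{n:H_n\ge k\}$.

\begin{lemma}\label{brown}
As $\lambda\to0$, $\tau_k/\ell\to\cL_k$ in law and $\E\tau_k/\ell\to\E\cL_k$. Moreover $\kappa\le\liminf_{\lambda\to0}\rho\ell\le e/\sqrt2$, and $\cL_k/k\to1/\kappa$ in probability as $k\to\infty$.
\end{lemma}
\begin{proof}
Consider ARW on $\{0,1,\dots\}$, reflecting at $0$, with $k$ particles started at $0$. By Lemma \ref{cap}, $\tau_k-1$ has the law of the rightmost site visited. Organize this system into runs as well: the chosen particle moves until it draws a sleep instruction.

Divide space by $\ell$. By Donsker's theorem, if the starting point of a run converges, then its minimum, maximum and endpoint converge jointly in law to those of a Brownian run. In the limit, almost surely, the endpoint differs from $0$ and from the positions of the other particles, and no sleeping particle lies exactly at the minimum or the maximum. So by induction the first $N$ runs converge jointly in law, together with the labels of the active particles.

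Fix $R$. In the Brownian model and for all small $\lambda$, each run passes $R$ with probability at least some $c_R>0$, wherever it starts. So the probability of $N$ runs without passing $R$ is at most $(1-c_R)^N$. It follows that $\tau_k/\ell\to\cL_k$ in law on $[0,\infty]$.

By \eqref{restart}, $\tau_{j+k}$ is stochastically dominated by the sum of independent copies of $\tau_j$ and $\tau_k$. By Doob's inequality, $\E(\tau_1/\ell)^2$ is bounded in $\lambda$. So $\cL_k$ is finite, the means converge, and $\cL_k$ inherits the same subadditivity.

Lemma \ref{stop} and monotone convergence give $\rho\ge k/\E\tau_k$, so $\liminf\rho\ell\ge\kappa$. Lemma \ref{first} gives $\rho\ell\le e/\sqrt2$. By subadditivity, $\E\cL_k/k\to1/\kappa$. Comparing $\cL_k$ with a sum of $\lceil k/j\rceil$ independent copies of $\cL_j$, for large fixed $j$, shows that $\E(\cL_k/k-1/\kappa)^+\to0$. Together these give convergence in $L^1$.
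\end{proof}

We now introduce a parameter $T$. We call an event \emph{likely} if the $\liminf$ of its probability as $\lambda\to0$ tends to $1$ as $T\to\infty$. By Lemma \ref{brown}, for all fixed $\alpha,\e>0$,
\begin{equation}\label{lln}
\big|H_{\lfloor\alpha T\ell\rfloor}-\alpha\kappa T\big|\le\e T\quad\text{is likely.}
\end{equation}

\subsection{A box is hardly better than a point}
Fix $\delta\in(0,1/9)$, and set
\[
n=\lfloor T\ell\rfloor,\qquad w=\lfloor\delta^2T^2\ell\rfloor,\qquad t=\lfloor\delta T\rfloor,\qquad B=[0,w]\times[0,t].
\]
Lemma \ref{first} shows that for $T\ge1$ and $k>0$,
\begin{equation}\label{tail}
\P(H_x(B)\ge t+k)\le CT^3e^{4x/\ell-2k}.
\end{equation}

\begin{lemma}\label{box}
It is likely that $H_n(B)\le(\kappa+9\delta)T$.
\end{lemma}
\begin{proof}
Let $m=\lfloor\delta T\ell\rfloor$ and $m'=\lfloor8\delta T\ell/\kappa\rfloor$. Let $(a',s')$ be a highest cell reached from $(0,0)$ at time $m'$. By \eqref{lln} it is likely that $s'\ge7\delta T$, and we work on this event. From now on we measure time and sites from $m'$.

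Consider the paths that start in $B'=(a',0)+B$. By Lemma \ref{inv}, their highest row has the law of $H(B)$. By \eqref{tail}, it is likely that all of them have rows at most $\bar s=\lfloor4\delta T\rfloor$ up to time $m$. In that case each such path $(a_x,s_x)$ satisfies $a_x+s_x\le\bar b_x$ for $x\le m$, where
\[
\bar b_0=a'+w+\bar s+1,\qquad\bar b_x=A_x(\bar b_{x-1})+\bar s+1 .
\]
Let $(a'_x,s')$ be the path from $(a',s')$ with $k=h=0$ at every step, and put $b'_x=a'_x+s'$.

We claim that it is likely that $b'_x\ge\bar b_x$ for some $x\le m$. Put $\Delta_x=\bar b_x-b'_x$ and $d=s'-\bar s-1$. For large $T$ we have $d\ge2\delta T$ and $dm\ge3w/2$. We have $\Delta_0\le w$, and while $\Delta_{x-1}>0$ the variable $\Delta_x+d$ is a sum of $\Delta_{x-1}$ fresh copies of $G$. Let $\sigma$ be the first time that $\Delta\le0$, and condition on $\F_{m'}$. Then $\E[\Delta_x;\,x<\sigma]\le w$. So $\Delta_{x\wedge\sigma}+d(x\wedge\sigma)$ is a martingale whose variance at time $m$ is at most $2mw$. On $\{\sigma>m\}$ it has increased by at least $w/2$. Chebyshev's inequality gives $\P(\sigma>m)\le8m/w=O(1/(\delta T))$, which proves the claim.

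On these likely events, take any path $(a_x,s_x)$ from $B'$. Let $x\le m$ be the first time with $b'_x\ge a_x+s_x$. Then $a'_x\le a_x$. This is clear if $x=0$, and otherwise
\[
a'_x=A_x(b'_{x-1})\le A_x(a_{x-1}+s_{x-1})\le a_x .
\]
So there is a shortcut from $(a'_x,s')$ to $(a_x,s_x)$. By Lemma \ref{cap}, the row $s_n$ is at most $H_{m'+n}$. By \eqref{lln}, it is likely that $H_{m'+n}\le(\kappa+9\delta)T$.
\end{proof}

\subsection{The upper bound}
Write $\bar H=H_n(B)$. Tile the cells by translates of $B$, and let $N$ be the number of tiles that contain a cell reached from $B$ at time $n$. Let $i\ge1$ be an integer. On $\{\bar H\le iT\}$, all these cells have columns in $[0,Z_n]$, where $Z_0=w$ and $Z_x=A_x(Z_{x-1}+\lfloor iT\rfloor+1)$. By \eqref{width},
\[
\big\|N\,\mathbf 1\{\bar H\le iT\}\big\|_2\le\Big(\frac{iT}{t+1}+1\Big)\Big(\frac{\|Z_n\|_2}{w+1}+1\Big)\le C\delta^{-3}i^2,
\]
with $C$ an absolute constant. Fix $\beta>0$. Since $\kappa+9\delta\le3$, the Cauchy--Schwarz inequality gives
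\[
\E\big[Ne^{\beta\bar H/T}\big]\le C\delta^{-3}\Big(e^{\beta(\kappa+9\delta)}+\sum_{i\ge1}i^2e^{\beta i}\,\P\big(\bar H>T\max\{\kappa+9\delta,\,i-1\}\big)^{1/2}\Big).
\]
Let $\lambda\to0$ and then $T\to\infty$. The terms with $i\le4$ vanish by Lemma \ref{box}. For $i\ge5$ the probability is at most $CT^3e^{-2(i-4)T}$ by \eqref{tail}, so the rest of the sum vanishes too. Lemma \ref{cover}, with $\beta/T$ in place of $\beta$, now gives
\[
\beta\limsup_{\lambda\to0}\rho\ell\le\beta(\kappa+9\delta)+\log(C\delta^{-3}).
\]
Divide by $\beta$, let $\beta\to\infty$, and then let $\delta\to0$. We obtain $\limsup\rho\ell\le\kappa$. With Lemma \ref{brown} and \eqref{ident}, this proves Theorem \ref{small}.\qed

\section{Proof of Theorem \ref{large}}\label{s:large}
Start from an interval with at most one particle per site, all active. We use the following legal procedure, which we call the \textbf{sweep}. Topple the leftmost active particle. If it jumps, keep moving it until it reaches an empty site or exits; this is legal because it shares each site on the way with another particle. Then repeat. At the start of each round, the particles to the left of the chosen one are asleep and those to its right are active.

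We run the sweep in continuous time. The chosen particle jumps left at rate $1$, jumps right at rate $1$ and falls asleep at rate $2\lambda$. Its walk after a jump is instantaneous. Suppose that it is at $x$ and that the $r-1$ sites to its left are occupied. By gambler's ruin, its walk reaches $x-r$ at rate $1/r$. The same holds on the right.

\subsection{The upper bound on $1-\mu_c$}
Let $D=\lfloor e^{2\lambda-2}/2\rfloor$. We show that $1-\mu_c\le4e^{2-2\lambda}$. This is trivial if $D<2$, so assume $D\ge2$.

Put one particle at each site outside $D\Z$, and stabilize $[1,mD-1]$ by the sweep. List the empty sites in order as $(y_i)_{i\in\Z}$, treating $0$ and $mD$ as infinite piles of empty sites. Initially $y_i=y_i^0$, the point of $[0,mD]$ closest to $iD$. Define
\[
Q=\sum_{i\in\Z}\big[(y_i-iD)^2-(y_i^0-iD)^2\big].
\]
Every term is nonnegative, and only finitely many are nonzero.

Suppose that the chosen particle is at $x\in(y_i,y_{i+1})$, and put $g=y_{i+1}-y_i$. The empty site $y_i$ moves to $x$ at rate $1/(x-y_i)$, and $y_{i+1}$ moves to $x$ at rate $1/(y_{i+1}-x)$. So the drift of $Q$ is
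\[
(x+y_i-2iD)-(x+y_{i+1}-2(i+1)D)=2D-g .
\]
The drift of the number $N$ of active particles is at most
\[
-2\lambda+\sum_{r<g}\frac1r\le-2\lambda+1+\log g\le-2\lambda+\log(2D)+\frac g{2D}.
\]
A walk that begins with a left jump makes $x-y_i$ jumps on average, and one that begins with a right jump makes $y_{i+1}-x$. So the total number $J$ of jumps has drift $g$.

Since $\log(2D)+2\le2\lambda$, the process $N+Q/D+J/(2D)$ is a nonnegative supermartingale. Hence the expected number of jumps in the whole stabilization is at most $2D^2m$.

Now shift this periodic configuration uniformly at random, which makes it stationary and ergodic. If it stayed active, then $u$ would be infinite everywhere. By monotonicity and periodicity, the expected number of jumps per site in $[1,mD-1]$ would then tend to infinity with $m$. So the configuration fixates, and $1-\mu_c\le1/D\le4e^{2-2\lambda}$.

\subsection{The lower bound on $1-\mu_c$}\label{s:lower}
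Let $B=[0,n]\times\{0\}$.

\begin{lemma}\label{full}
If $n\ge e^{2\lambda}$, then $\P(H_n(B)=n)\le12e^{2\lambda+1}/n$.
\end{lemma}
\begin{proof}
Let $\eta\equiv1$. By Lemma \ref{inv}, the probability in question is that of finding an $\eta$-path from $B$ that stays in row $0$ up to time $n$. By Lemma \ref{dict}(b), such a path gives a supersolution on $[1,n]$, with both ends reflecting, that has at most $n$ reflections at the left end. By Lemma \ref{lap}, the sweep then ends with at most $n$ such reflections.

Kill the sweep at each reflection at the left end, independently with probability $1/(n+1)$. Let $f(z)$ be the probability that it ends without being killed, when started with the sites $1,\dots,z$ asleep and the rest active. Then $f(n)=1$. Since $(1-\frac1{n+1})^n\ge e^{-1}$, we have $\P(H_n(B)=n)\le ef(0)$.

In state $z<n$, the chosen particle wakes at least $r$ others at rate $1/r$, for $1\le r\le z$. The killing acts like an absorbing site at $-n$, so it occurs at rate $1/(z+1+n)$. Walks to the right change nothing. Put $g(z)=(f(z)-f(z-1))/f(0)$. The harmonicity of $f$ at $z-1$ reads
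\[
2\lambda\,g(z)=\sum_{r=1}^{z-1}\frac{g(z-r)}r+\frac1{z+n},\qquad1\le z\le n .
\]
So $g\ge\tilde g$, where $\tilde g$ solves the same recursion for all $z\ge1$ with $1/(2n)$ as the last term. For small $s>0$,
\[
\sum_{z\ge1}\tilde g(z)s^z=\frac s{2n(1-s)\big(2\lambda+\log(1-s)\big)}=\frac s{2n}\int_0^\infty e^{-2\lambda y}(1-s)^{-y-1}\,dy .
\]
Dividing by $1-s$ and extracting the coefficient of $s^n$, we get
\[
\frac1{f(0)}\ge\sum_{z=1}^n\tilde g(z)=\frac1{2n}\int_0^\infty e^{-2\lambda y}\frac{\Gamma(n+1+y)}{\Gamma(n)\Gamma(y+2)}\,dy
\ge\frac12\int_1^2\frac{(ne^{-2\lambda})^y}{\Gamma(y+2)}\,dy\ge\frac{ne^{-2\lambda}}{12}.
\]
We used $\Gamma(n+1+y)\ge n^{y+1}\Gamma(n)$, which follows from the log-convexity of $\Gamma$.
\end{proof}

Take $n=\lceil4800\,e^{2\lambda+1}\rceil$, so that $\P(H_n(B)=n)\le1/400$. A path from $B$ that ends in row $n-d$ at time $n$ has $(x-d)^+\le s_x\le x$ for all $x\le n$. Its column therefore lies between $a^-_x$ and $a^+_x$, where $a^-_0=0$, $a^+_0=n$ and
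\[
a^-_x=A_x\big(a^-_{x-1}+(x-1-d)^+\big),\qquad a^+_x=A_x(a^+_{x-1}+x).
\]
The difference $a^+-a^-$ satisfies \eqref{width} with $w=n$ and $k=d+1$. So the cells reached in row $n-d$ can be covered by $N_d$ translates of $B$ in that row, where $\E N_d\le d+3$.

For the top row, \eqref{width} gives $\|N_0\|_2\le5$, and we can take $N_0=0$ unless $H_n(B)=n$. Hence $\E N_0\le5/20$. Lemma \ref{cover} with $\beta=3$ yields
\[
3\rho n\le3n+\log\Big(\frac14+\sum_{d\ge1}(d+3)e^{-3d}\Big)\le3n-\log2 .
\]
Thus $1-\rho\ge(\log2)/(3n)\ge ce^{-2\lambda}$. By \eqref{ident}, this completes the proof of Theorem \ref{large}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
The law of the $G$'s does not depend on $\lambda$. Given them, $H_n$ is a bounded increasing function of finitely many marks. So $\E H_n$ is continuous and nondecreasing in $\lambda$. By \eqref{ident} and \eqref{rho}, $\mu_c$ is nondecreasing and lower semicontinuous. With Theorems \ref{small} and \ref{large}, this shows that $\{\lambda:\mu_c(\lambda)\le\mu\}$ is an interval $(0,\lambda_\mu]$, and it gives the asymptotics of $\lambda_\mu$. Theorem \ref{main} finishes the proof.
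\end{proof}

\section{Concluding Remarks and Open Questions}\label{s:open}
Theorem \ref{main} decides fixation on $\Z$ in terms of $\mu_c$ for every stationary ergodic state of active particles. The following questions are not answered here.
\begin{enumerate}
\item \textbf{The constants.} We have not computed $\kappa$, and our bounds only place it between $0.90$ and $1.93$. We also do not know whether $e^{2\lambda}(1-\mu_c(\lambda))$ converges as $\lambda\to\infty$.
\item \textbf{A rate at criticality.} Lemma \ref{key} shows that the number of particles leaving a critical interval is not tight. Does it grow at least like a power of the length?
\item \textbf{Higher dimensions.} Does ARW on $\Z^d$ stay active at its critical density when $d\ge2$? Our proof explores the sites in order and needs a boundary of two points, so it is confined to the line.
\end{enumerate}

\end{document}
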